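\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Arg}{\operatorname{Arg}}
\renewcommand{\Re}{\operatorname{Re}}
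\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Complex Time and the Ionization of Atoms]
{Complex Time and the Ionization of Atoms by Circularly Polarized Light}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We study an atom with any number of electrons in a circularly polarized
electric field of arbitrary nonzero amplitude and arbitrary frequency. We prove
that the monodromy operator has no eigenvalue other than, possibly, the
threshold $1$, so that every resonance away from the threshold has strictly
positive width. For each amplitude we exclude the threshold at all but countably
many frequencies, and at those frequencies we obtain complete ionization. The
proof continues a bound state to complex times and positions, using an expansion
of the Coulomb propagator in Gaussians and the maximum principle for electrical
networks.
\end{abstract}
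\maketitle

\section{Introduction}

An atom in a periodic electric field is expected to lose an electron sooner or
later, whatever the strength and frequency of the field. For weak fields this is
the prediction of Fermi's golden rule. For strong fields the expectation is less
secure: ionization rates can fall as the intensity rises \cite{Gav02}, and a
circularly polarized field supports the very long-lived \emph{Trojan} wave
packets \cite{BKE94}. The mathematical question is whether a rate can ever be
exactly zero, or in other words whether the driven atom can have a bound state.

In this paper we shall treat a circularly polarized field and an atom or ion
with $n$ electrons and a fixed nucleus of charge $Z$. In the dipole
approximation and the velocity gauge, and after removal of the constant
ponderomotive term, the Hamiltonian on $L^2(\R^{3n})$ is
\[
H(t)=\sum_{j=1}^n\Bigl(\frac{p_j^2}{2}-\frac{Z}{|x_j|}
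-\alpha\,(\cos\omega t,\sin\omega t,0)\cdot p_j\Bigr)
+\sum_{i<j}\frac1{|x_i-x_j|}.
\]
Here $\alpha$ is the amplitude of the vector potential, so that the electric
field has strength $\alpha\omega$. Let $U(t,s)$ be the propagator. The
\emph{bound states} are the eigenvectors of the \emph{monodromy operator}
$M=U(2\pi/\omega,0)$. The point $1$ in the spectrum of $M$ is the
\emph{threshold} at which all the electrons can escape with zero drift velocity.
Our main result is the following.

\begin{theorem*}[See Section~\ref{sec-absence}]
For every $n\ge1$, $Z\in\R$, $\alpha>0$ and $\omega>0$, the monodromy operator
has no eigenvalue other than, possibly, $1$.
\end{theorem*}

It follows that no resonance away from the threshold can reach zero width as the
field is varied. We work on the whole of $L^2(\R^{3n})$, so spin and statistics
make no difference. A separate argument deals with the threshold.

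\begin{theorem*}[See Section~\ref{sec-threshold}]
Fix $n$, $Z$ and $\alpha>0$. For every $\omega>0$ outside a countable set, the
spectrum of $M$ is purely absolutely continuous, and the atom ionizes
completely:
\[
\lim_{t\to\pm\infty}\int_{|x|\le R}|U(t,0)f|^2\,dx=0
\qquad \forall f\in L^2(\R^{3n})\quad\forall R>0 .
\]
\end{theorem*}

We have not been able to show that the countable set is empty. At a frequency in
that set the conclusions hold on the orthogonal complement of $\ker(M-1)$.

The spectral theory of driven atoms has been developed mainly for weak fields.
Yajima \cite{Yaj82} used complex dilations to show how bound states turn into
resonances, Tip \cite{Tip83} applied dilations to circular polarization, and
Graffi, Grecchi and Silverstone \cite{GGS85} treated perturbation theory for
many-body systems. For fields of any strength, M{\o}ller and Skibsted
\cite{MS04} proved a limiting absorption principle for many-body Coulomb
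systems, and showed that non-threshold bound states, should there be any, decay
exponentially. Beyond perturbation theory, bound states have been excluded in
various one-particle models, which are surveyed in \cite{CLST10}. The closest to
ours are the one-dimensional point interaction in a dipole field of Costin,
Lebowitz and Stucchio \cite{CLS08}, the rotating point interactions of Correggi
and Dell'Antonio \cite{CD04}, and the Coulomb problem with a special non-dipole
forcing of Costin, Lebowitz and Tanveer \cite{CLT10}. We know of no published
result of this kind for a many-electron atom in a periodic dipole field.

Here is an outline of the proof. A non-threshold bound state is both outgoing
and incoming, and so it can be dilated by $e^{i\theta}$ for both signs of
$\theta$. It also extends to complex times. In the Kramers--Henneberger frame
\cite{Hen68} the field disappears and the nucleus moves on a circle; at complex
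times the nucleus runs off to infinity in a null direction. Far from the
nucleus, the state behaves like a decaying free wave $e^{-\kappa|X|}$. Such a
wave is singular on the complex cone $X\cdot X=0$, while the bound state is
holomorphic on part of that cone. We shall exploit this mismatch by attaching a
holomorphic disc to the outgoing and incoming regions. The maximum principle on
the disc gives more decay than the equation can sustain.

The main work is to carry the decay of the state from real time to the boundary
of the disc, where the obvious estimates lose a factor $e^{C|X|^2}$. For this we
expand the propagator in Gaussians. Each Gaussian is governed by an electrical
network with one wire for each electron, in which the nucleus is the ground.
The signs that we need come from the maximum principle on the network.

Several of the ingredients are borrowed. Section~\ref{sec-dilations} is the
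theory of Aguilar, Balslev and Combes \cite{AC71,BC71}, in the form that we
need. The use of Carlson-type theorems to exclude dilation-analytic
eigenfunctions goes back to Simon \cite{Sim74} and Balslev \cite{Bal75}. Complex
times are standard in the physics of ionization \cite{PPT66}, and so is the
analogy between Schwinger parameters and circuits in the study of Feynman graphs
\cite[Ch.~18]{BD65}.

\section{The Monodromy Operator and Complex Dilations}
\label{sec-dilations}

In this section we shall set up an induction on the number of electrons, and
collect the Hilbert space properties of a non-threshold bound state. Throughout
the paper $c$ and $C$ denote positive constants that may change from line to
line.

\subsection{The rotating frame}
\label{subsec-rotating}

Put $x_0=0$. For a pair $\gamma=(i,j)$ with $0\le i<j\le n$ we write
\[
x_\gamma=x_j-x_i\quad\text{and}\quad q_\gamma(x)=x_\gamma\cdot x_\gamma .
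\]
The dot product is always complex \emph{bilinear}. We call $\gamma$
\emph{nuclear} if $i=0$, and \emph{electronic} otherwise. After rescaling space
and time and shifting the origin of time, we may assume that $\omega=1$ and
\[
H(t)=T+V-\dot a(t)\cdot P,\qquad a(t)=-\alpha(\cos t,\sin t,0),\quad\alpha>0 .
\]
Here $T=-\Delta/2$, $P=\sum_jp_j$ and $V=\sum_\gamma Z_\gamma/|x_\gamma|$, the
$Z_\gamma$ are real, and $Z_\gamma\ge0$ when $\gamma$ is electronic. The nucleus
together with any subset of the electrons is a system of the same form, which we
call a \emph{subsystem}.

By Hardy's inequality, $V$ is bounded from the Sobolev space $H^1$ to $L^2$. So
$H(t)$ is self-adjoint on $H^2$, and $U(t,s)$ preserves $H^2$. Let $L$ be the
total angular momentum about the third axis. Since $H(t)=e^{-itL}H(0)e^{itL}$,
the operators $e^{itL}U(t,0)$ form a unitary group $e^{-itK}$, and
$M=e^{-2\pi iK}$. Thus the eigenvalues of $M$ are the numbers $e^{-2\pi iE}$,
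with $E$ an eigenvalue of $K$. Finally, let $\cC$ be complex conjugation
composed with reflection of the second coordinate of every electron. It commutes
with $L$ and $K$.

\subsection{The dilated monodromy operator}

Let $D=(x\cdot p+p\cdot x)/2$. For $f\in\dom(e^{-\theta D})$ we write
$f_\theta=e^{-3in\theta/2}e^{-\theta D}f$. This is the analytic continuation of
$s\mapsto f(e^sx)$ to $s=i\theta$. Let
\[
H_\theta(t)=e^{-2i\theta}T+e^{-i\theta}\bigl(V-\dot a(t)\cdot P\bigr).
\]
For $0<\theta<\pi/2$ the equation $i\partial_tf=H_\theta(t)f$ is parabolic. Its
Dyson series around $e^{-2i\theta}T$ converges to a propagator $U_\theta(t,s)$,
$t\ge s$. The propagator and its adjoint map $L^2$ to $H^1$ with norm
$O((t-s)^{-1/2})$ as $t\downarrow s$, and for $t>s$ solutions are differentiable
and lie in $H^2$. We put $M_\theta=U_\theta(2\pi,0)$.

If $f$ and $g$ are entire vectors for $D$, then
\begin{equation}
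\label{eq-matrix}
\langle g,U(t,0)f\rangle
=e^{3in\theta}\langle g_{-\theta},U_\theta(t,0)f_\theta\rangle .
\end{equation}
Indeed the right-hand side extends holomorphically in the dilation parameter and
is unchanged by real dilations, so it is independent of $\theta$. As
$\theta\downarrow0$ the forms $\Im H_\theta(t)$ are uniformly bounded above, so
the propagators are uniformly bounded. They converge strongly to $U(t,0)$ by
Duhamel's formula on $H^2$.

Let $\Sigma=\{|z|<1\}\cup\{1\}$.

\begin{proposition}
\label{prop-abc}
Assume that for every subsystem with fewer than $n$ electrons the dilated
monodromy operators, for $0<\theta<\pi/2$, have spectrum in $\Sigma$.
\begin{enumerate}[\rm (a)]
\item For $0<\theta<\pi/2$, the set $\Spec(M_\theta)\setminus\Sigma$ is the set
of eigenvalues of $M$ other than $1$.
\item If $\psi$ is an eigenvector of $M$ for such an eigenvalue, then
$\psi_\theta$ exists for $0<\theta<\pi/2$, and
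$\|e^{c|x|}\psi_\theta\|\le C$ with constants that are locally uniform in
$\theta$.
\item $M$ has no singular continuous spectrum.
\end{enumerate}
\end{proposition}

\begin{proof}
For a nonempty set $F$ of electrons, let $M_{\theta,F}$ be the dilated monodromy
operator obtained by deleting the interactions between $F$ and the other
particles, the nucleus included. The total momentum of $F$ is now conserved, and
$\dot a$ has mean zero. So $M_{\theta,F}$ is the tensor product of the operator
for a smaller subsystem with
\[
\exp\bigl(-2\pi i(e^{-2i\theta}T_F+e^{-i\theta}V_F)\bigr),
\]
where $T_F$ and $V_F\ge0$ are the kinetic and potential energies of $F$. The
operator $e^{-2i\theta}T_F+e^{-i\theta}V_F$ has numerical range in the sector
$-2\theta\le\arg z\le-\theta$. By the spectral mapping theorem for holomorphic
semigroups the exponential has spectrum in $\Sigma$. Since $\Sigma$ is closed
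under products, $\Spec(M_{\theta,F})\subseteq\Sigma$.

Choose a smooth partition of unity $J_0^2+\sum_FJ_F^2=1$ as follows. The
function $J_0$ is compactly supported. Each $J_F$ vanishes near $0$, is
homogeneous of degree zero near infinity, and is supported where $F$ is at
distance at least $c|x|$ from the other particles. The operators $J_0M_\theta$
and $M_\theta J_0$ are compact. So are $M_\theta J_F-J_FM_{\theta,F}$ and
$J_FM_\theta-M_{\theta,F}J_F$, because in Duhamel's formula they involve a
first-order operator whose coefficients tend to zero at infinity. Therefore, for
$z\notin\Sigma$, the operator
\[
\textstyle\sum_FJ_F(M_{\theta,F}-z)^{-1}J_F-z^{-1}J_0^2
\]
inverts $M_\theta-z$ modulo compact operators. By the analytic Fredholm theorem,
$(M_\theta-z)^{-1}$ is meromorphic near the connected set $\C\setminus\Sigma$,
with polar parts of finite rank.

From \eqref{eq-matrix} we get, first for large $z$ and then for $|z|>1$,
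\[
\langle g,(M-z)^{-1}f\rangle
=e^{3in\theta}\langle g_{-\theta},(M_\theta-z)^{-1}f_\theta\rangle .
\]
The left-hand side is $O((|z|-1)^{-1})$, and the vectors $f_\theta$ and
$g_{-\theta}$ are dense. So there are no poles outside the unit circle, and a
pole $z\ne1$ on the circle is simple. If $\Pi$ is the eigenprojection of $M$ at
a point $z\ne1$ of the circle, and $\Pi_\theta$ is the Riesz projection of
$M_\theta$ there, then
$\langle g,\Pi f\rangle=e^{3in\theta}\langle g_{-\theta},\Pi_\theta
f_\theta\rangle$. This proves (a). It also shows that $\Pi$ has finite rank and
that $(\Pi f)_\theta=\Pi_\theta f_\theta$, so that $\psi_\theta$ exists and lies
in the range of $\Pi_\theta$. The resolvent matrix elements of $M$ continue
across the circle away from a closed countable set, and this gives (c).

For the decay we use the method of Combes and Thomas \cite{CT73}. Replacing $p$
by $p+ik$ gives an entire family $M_\theta(k)$, $k\in\C^{3n}$, which equals
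$e^{k\cdot x}M_\theta e^{-k\cdot x}$ for imaginary $k$. The Riesz projections
$\Pi_\theta(k)$ are holomorphic for small $k$, locally uniformly in $\theta$.
By analytic continuation $e^{k\cdot x}\Pi_\theta f=\Pi_\theta(k)e^{k\cdot x}f$
for compactly supported $f$. Finitely many such vectors $\Pi_\theta f$ form a
basis for the range of $\Pi_\theta$, locally in $\theta$, and (b) follows.
\end{proof}

\subsection{Bound states at complex times}
\label{subsec-complex-times}

From here to the end of Section~\ref{sec-absence} we shall assume the hypothesis
of Proposition~\ref{prop-abc}, and fix a vector $\psi$ with
\[
K\psi=E\psi,\qquad E\in\R\setminus\Z,\qquad \cC\psi=\psi .
\]
The last condition costs nothing, since $\cC$ commutes with $K$. It gives
$\psi_{-\theta}=\cC\psi_\theta$, so that $\psi_\theta$ exists for all
$|\theta|<\pi/2$. Our goal is to prove that $\psi=0$.

Let $\psi_{\theta,l}$ be the component of $\psi_\theta$ on which $L=l$, and put
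\[
u_\theta(t)=\sum_{l\in\Z}e^{-i(E+l)t}\psi_{\theta,l}
\quad\text{and}\quad b(t)=e^{|\Im t|}.
\]

\begin{lemma}
\label{lem-entire}
For $|\theta|<\pi/2$, the function $u_\theta$ is entire with values in $H^2$,
and $i\partial_tu_\theta=H_\theta(t)u_\theta$. Moreover
$\|u_\theta(t)\|\le e^{Cb(t)^2}$, locally uniformly in $\theta$. For
$0<\theta<\pi/2$ we have $\|e^{c|x|}u_\theta(t)\|\le C$, locally uniformly in
$\theta$ and $t$.
\end{lemma}

\begin{proof}
Let $0<\theta<\pi/2$. Formula \eqref{eq-matrix} extends by continuity to
$f=\psi$, and gives $U_\theta(t,0)\psi_\theta=e^{-it(E+L)}\psi_\theta$. Hence
$\psi_\theta\in H^2$ and $(H_\theta(0)-L-E)\psi_\theta=0$. For large $|l|$ we
have
\[
|e^{-2i\theta}p^2/2-E-l|\ge c\,(p^2+|l|),
\]
so $(e^{-2i\theta}T-E-l)^{-1}$ maps $H^{-1}$ to $L^2$ with norm $O(|l|^{-1/2})$.
Since $V$ preserves $l$ and $\dot a(0)\cdot P$ changes it by one, it follows
that
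\[
\|\psi_{\theta,l}\|\le C|l|^{-1/2}
\bigl(\|\psi_{\theta,l-1}\|+\|\psi_{\theta,l+1}\|\bigr).
\]
Taking suprema over $|l|\ge l_0$ and iterating, we get
$\|\psi_{\theta,l}\|\le C^{|l|+1}/\sqrt{|l|!}$. The equation upgrades this to a
bound of the same form in $H^2$. The bound holds at $-\theta$ by symmetry, and
on $[-\theta,\theta]$ by the three lines theorem. The equation for the
components continues analytically in $\theta$, and summing the series gives the
first two assertions. For the last, interpolate the bound on
$\|\psi_{\theta,l}\|$ with $\|e^{c|x|}\psi_{\theta,l}\|\le C$.
\end{proof}

\section{Electrical Networks}
\label{sec-networks}

In this section we shall study the quadratic forms that will appear in the
Gaussian expansion of the propagator. The constants here depend only on $n$. In
particular they do not depend on the number or the strength of the connections
in the network.

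\subsection{Networks and the comparison principle}

\begin{defn}
A \emph{network} $\Gamma$ of length $S$ is a finite list of triples
$(\gamma_l,r_l,\xi_l)$, where the $\gamma_l$ are pairs, $0<r_1<r_2<\dots<S$, and
$\xi_l>0$. For $f,g\in H^1([0,S];\R^n)$ we put $f_0=g_0=0$ and
\[
Q(f,g)=\int_0^S\sum_{j=1}^nf_j'g_j'\,dr
+\sum_l\xi_l\,f_{\gamma_l}(r_l)\,g_{\gamma_l}(r_l).
\]
Given a function $\beta$ on $[0,S]$, we say that $f$ is
\emph{$\beta$-harmonic} if
\[
Q(f,g)=\sum_{\gamma_l\ \mathrm{nuclear}}\xi_l\,\beta(r_l)\,g_{\gamma_l}(r_l)
\]
whenever $g(0)=g(S)=0$. If this holds whenever $g(0)=0$, we say that $f$ has a
\emph{free end}; this is the extra condition $f'(S)=0$.
\end{defn}

One should picture $n$ parallel wires. The triple $(\gamma,r,\xi)$ is a
conductance $\xi$, placed at position $r$, that joins two wires or joins one
wire to the ground, and $\beta$ is the potential of the ground. There is a
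unique $\beta$-harmonic function with given values at both ends, and a unique
one with a given value at $0$ and a free end. All these notions extend by
linearity to functions whose components have values in $\C^3$.

\begin{lemma}
\label{lem-comparison}
Let $f$ be real and $\beta$-harmonic, and let $\ell$ be an affine function on an
interval $I\subseteq[0,S]$. If $\beta\le\ell$ on $I$, and $f_j\le\ell$ at both
ends of $I$ for all $j$, then $f_j\le\ell$ on $I$ for all $j$. Moreover, the
solutions of both boundary problems increase with $\beta$ and with the given
boundary values.
\end{lemma}

\begin{proof}
Test the equation with $g_j=(f_j-\ell)_+$ on $I$, extended by zero. The integral
term is $\int|g'|^2$. Each electronic term $\xi f_\gamma g_\gamma$ and each
nuclear term $\xi(f_\gamma-\beta)g_\gamma$ is nonnegative. So $g=0$. The same
argument with $\ell=0$ and $I=[0,S]$ gives the last assertion.
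\end{proof}

Let $h^j$ be the $0$-harmonic function with a free end whose value at $0$ is the
$j$th unit vector. Put $h=\sum_jh^j$, and $h_x=\sum_jh^jx_j$ for
$x\in\C^{3n}$. The function $1-h$ is $1$-harmonic, so the lemma gives
$h^j_i\ge0$ and $0\le h_i\le1$. We define positive measures on $[0,S]$, and a
number $G$, by
\[
\mu_j=\sum_{\gamma_l\ \mathrm{nuclear}}\xi_l\,h^j_{\gamma_l}(r_l)\,\delta_{r_l},
\qquad \mu=\sum_j\mu_j,\qquad G=\int\min(r,1)\,d\mu(r).
\]
The measures record the current that flows to the ground.

Let $k$ be a scalar function with $k(0)=0$. If we test the equation for $h^j$
with $(k,\dots,k)$, then the electronic terms drop out, and
\begin{equation}
\label{eq-current}
-\int_0^S\sum_i(h^j_i)'\,k'\,dr=\int k\,d\mu_j .
\end{equation}
With $k=\min(\,\cdot\,,r)$ this gives
\begin{equation}
\label{eq-deficit}
\sum_i\bigl(1-h_i(r)\bigr)=\int\min(r,s)\,d\mu(s)\le(1+r)G
\quad\text{and}\quad \int r\,d\mu\le n .
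\end{equation}

\subsection{The critical value of the action}

Let $x\in\C^{3n}$, and let $A\colon[0,S]\to\C^3$ be smooth, with $A(0)=0$. On
paths with $y(0)=x$, the action
\[
\cA(y)=\int_0^S\sum_j(y_j'-A')\cdot(y_j'-A')\,dr
+\sum_l\xi_l\,q_{\gamma_l}(y(r_l))
\]
has a unique critical point $y$, which is its minimum when the data are real. We
put
\[
\cE=\cA(y)\quad\text{and}\quad m=y(S).
\]

\begin{lemma}
\label{lem-action}
There are numbers $c_\gamma\ge0$, and a positive semidefinite real bilinear form
$\cR$ on scalar functions vanishing at $0$, such that
\[
\cE=\sum_{\gamma\ \mathrm{electronic}}c_\gamma q_\gamma(x)
+\sum_j\int\bigl(x_j\cdot x_j+2x_j\cdot A(r)\bigr)\,d\mu_j(r)+\cR(A,A),
\]
where $\cR(A,A)$ is summed over the three components of $A$. For real $k$,
\begin{equation}
\label{eq-R}
\cR(k,k)\le n\int_0^Sk'^2\,dr\quad\text{and}\quad
\cR(k,k)\le G\int_0^S(1+r)\,k'^2\,dr+\int k^2\,d\mu .
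\end{equation}
\end{lemma}

\begin{proof}
Let $\cR(k,k)$ be the minimum of
$Q(f,f)-2\int\sum_jf_j'k'+n\int k'^2$ over all $f$ with $f(0)=0$. Write
$y=h_x+f$, with $f(0)=0$. Since $Q(h_x,f)=0$, formula \eqref{eq-current} gives
\[
\cE=Q(h_x,h_x)+2\sum_j\int x_j\cdot A\,d\mu_j+\cR(A,A).
\]
For $i\ne j$ we have $Q(h^i,h^j)=-(h^i_j)'(0)\le0$. The row sums of this matrix
are $Q(h^j,h)=Q(h^j,1)=\mu_j([0,S])$. This gives the formula for $\cE$, with
$c_{(i,j)}=-Q(h^i,h^j)$.

The first bound on $\cR$ comes from the trial function $f=0$. For the second,
take $f=kh$. Since $Q(h,k^2h)=0$, we have $Q(kh,kh)=\int k'^2|h|^2$. Applying
\eqref{eq-current} to $k^2$, we find that the trial value is
\[
\int_0^Sk'^2\sum_i(1-h_i)^2\,dr+\int k^2\,d\mu ,
\]
and \eqref{eq-deficit} finishes the proof.
\end{proof}

\subsection{The position of the free end}

Define a positive $n\times n$ matrix $\Lambda$ by
\[
v^t\Lambda v=\min\{\,Q(g,g):g(0)=0,\ g(S)=v\,\}.
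\]
Evidently $\Lambda\ge1/S$. On $\C^{3n}$ we shall write
$\Lambda[v]=\sum\Lambda_{ij}\,v_i\cdot v_j$ for the bilinear form, and
$|v|_\Lambda$ for the corresponding Hermitian norm.

Denote by $\chi_\beta$ the $\beta$-harmonic function with a free end that
vanishes at $0$. Let $B(r)=A(S)-A(r)$. If we add $B$ to every component of the
critical path, we obtain a $B$-harmonic function with a free end. Since
$B(S)=0$, this means that
\begin{equation}
\label{eq-mean}
m=h_{x+A(S)}(S)+\chi_B(S).
\end{equation}
Here and below, a vector in $\C^3$ is added to a configuration by adding it to
every electron.

\begin{lemma}
\label{lem-free-end}
The following estimates hold.
\begin{enumerate}[\rm (a)]
\item $|h_x(S)|_\Lambda\le C|x|/\sqrt S$.
\item If $|\beta(r)|\le\beta_0(1-r/S)$, then
$|\chi_\beta(S)|_\Lambda\le C\beta_0/\sqrt S$.
\item If $|\beta(r)|\le\beta_0e^{-r/2}$, and $\beta(r)=0$ for $r\ge3S/4$, then
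$|\chi_\beta(S)|_\Lambda\le C\beta_0\sqrt{G/S}$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat real scalar data. Let $f$ be the function in question. Let
$f^\circ$ solve the same equation, with $f^\circ(0)=f(0)$ and $f^\circ(S)=0$.
Then $f-f^\circ$ is $0$-harmonic and vanishes at $0$, so
$\Lambda f(S)=(f-f^\circ)'(S)=-(f^\circ)'(S)$. Since $\Lambda^{-1}\le S$,
\[
|f(S)|_\Lambda\le\sqrt S\,|(f^\circ)'(S)| .
\]
Parts (a) and (b) follow by comparing $\pm f^\circ$ with a multiple of $1-r/S$.

For (c), take $\beta_0=1$. By monotonicity and \eqref{eq-deficit},
\[
|f_j^\circ(r)|\le1-h_j(r)\le\min\bigl(1,(1+r)G\bigr).
\]
We claim that $|f_j^\circ|\le C\sqrt G$ everywhere. This is clear unless
$0<G<1$. In that case it follows from the last display for $r\le\log(1/G)$. On
the rest of $[0,S]$ we have $|\beta|\le\sqrt G$, and the claim follows by
comparison with a constant. Finally, comparison on $[3S/4,S]$ gives
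$|f_j^\circ|\le4C\sqrt G\,(1-r/S)$ there, which bounds $(f^\circ)'(S)$ as
required.
\end{proof}

\section{Continuation to Complex Configurations}
\label{sec-continuation}

In this section we shall assemble the functions $u_\theta$ into one holomorphic
function. Then we shall prove our main estimate, which transports decay from
real to complex times.

\subsection{The Gaussian expansion}

Fix $|\theta|<\pi/2$, $t\in\C$ and $S\ge1$. For $0\le r\le S$ put
\begin{equation}
\label{eq-path}
t_r=t+ire^{2i\theta}\quad\text{and}\quad A(r)=a(t)-a(t_r).
\end{equation}
We shall call this the \emph{path of angle $\theta$}. Along it, the equation of
Lemma~\ref{lem-entire} is a heat equation:
\[
-\partial_ru_\theta(t_r)
=\bigl(\tfrac12\Delta-e^{i\theta}V+v(r)\cdot\nabla\bigr)u_\theta(t_r),
\qquad v=e^{-i\theta}(A',\dots,A').
\]
Let $W$ be Brownian motion in $\R^{3n}$, started at $0$. Coulomb potentials
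belong to the Kato class, so by Khasminskii's lemma (see
\cite[Sec.~B.1]{Sim82}), for every $s>0$ there is a constant $C$ with
\begin{equation}
\label{eq-khas}
\sup_x\ \EE\exp\Bigl(s\int_0^S\sum_\gamma|(x+W_r)_\gamma|^{-1}dr\Bigr)
\le e^{CS}.
\end{equation}
The Feynman--Kac and Cameron--Martin formulas give
\begin{equation}
\label{eq-FK}
u_\theta(t,x)=\EE\Bigl[e^{\int_0^Sv\cdot dW-\frac12\int_0^Sv\cdot v\,dr
-e^{i\theta}\int_0^SV(x+W_r)\,dr}\;u_\theta(t_S,x+W_S)\Bigr].
\end{equation}
They are valid for complex coefficients because both sides are entire in the
drift and in the coupling constant.

With $S=1$, the Cauchy--Schwarz inequality gives
$|u_\theta(t,x)|^2\le e^{Cb(t)^2}\,\EE|u_\theta(t_1,x+W_1)|^2$. So
Lemma~\ref{lem-entire} yields the pointwise bounds
\begin{align}
|u_\theta(t,x)|&\le e^{Cb(t)^2}&&(t\in\C,\ |\theta|<\pi/2),\label{eq-sup}\\
|u_\theta(t,x)|&\le Ce^{-c|x|}&&(t\in\R,\ 0<\theta<\pi/2).\label{eq-decay}
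\end{align}
Both are locally uniform in $\theta$.

For a network $\Gamma$ of length $S$ and a point $x\in\C^{3n}$, form $\cE$, $m$
and $\Lambda$ from $x$ and $A$ as in Section~\ref{sec-networks}, and put
\[
\cG=\det(\Lambda/2\pi)^{3/2}\int_{\R^{3n}}
\exp\bigl(-\tfrac12\Lambda[x'-e^{-i\theta}m]\bigr)\,u_\theta(t_S,x')\,dx' .
\]

\begin{proposition}
\label{prop-expansion}
There is a complex measure $\nu$ on the networks of length $S$, independent of
$t$ and $x$ and of total variation at most $e^{CS}$, such that
\begin{equation}
\label{eq-expansion}
\int\exp\bigl(-\tfrac12e^{-2i\theta}\cE\bigr)\,\cG\;d\nu(\Gamma)
\end{equation}
equals $u_\theta(t,e^{-i\theta}x)$ when $x\in e^{i\theta}\R^{3n}$. If
$\Re(e^{-2i\theta}q_\gamma(x))\ge0$ for all $\gamma$, and $|A'|\le b$, then the
integrand is bounded in modulus by
\begin{equation}
\label{eq-general}
\sup|u_\theta(t_S,\cdot)|\cdot
\exp C\bigl(b|x|+b^2S+|\Im(e^{-i\theta}x)|^2/S\bigr).
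\end{equation}
\end{proposition}

\begin{proof}
Expand the exponential of the potential in \eqref{eq-FK} as a time-ordered
series, and insert
\[
\frac1{|x_\gamma|}=\int_0^\infty e^{-\xi q_\gamma(x)/2}\,
\frac{d\xi}{\sqrt{2\pi\xi}} .
\]
Fubini's theorem applies, thanks to \eqref{eq-khas}, and the terms are indexed
by networks. Suppose first that the drift is real. Then the term for $\Gamma$ is
a Gaussian integral whose action is $\frac12\cA$, formed from $e^{-i\theta}x$
and $e^{-i\theta}A$. Translating by the minimizing path, we find that it equals
\[
w_\Gamma\exp\bigl(-\tfrac12e^{-2i\theta}\cE\bigr)\,\cG,\qquad\text{where}\quad
w_\Gamma=\EE\exp\Bigl(-\tfrac12\sum_l\xi_l\,q_{\gamma_l}(W_{r_l})\Bigr).
\]
This identity extends to complex drifts by analytic continuation. So we may take
\[
d\nu=w_\Gamma\prod_l\frac{-e^{i\theta}Z_{\gamma_l}\,d\xi_l\,dr_l}
{\sqrt{2\pi\xi_l}} .
\]
Reversing the expansion, we see that its total variation is
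$\EE\exp\int_0^S\sum_\gamma|Z_\gamma|/|(W_r)_\gamma|\,dr$, which is at most
$e^{CS}$.

For the last assertion, Lemma~\ref{lem-action}, the bound $|A(r)|\le br$ and
\eqref{eq-deficit} give $-\Re(e^{-2i\theta}\cE)\le C(b|x|+b^2S)$. Moreover
\[
|\cG|\le\sup|u_\theta(t_S,\cdot)|\cdot
\exp\bigl(\tfrac12|\Im(e^{-i\theta}m)|_\Lambda^2\bigr).
\]
The norm in the exponent is at most $C(|\Im(e^{-i\theta}x)|+bS)/\sqrt S$, by
\eqref{eq-mean} and parts (a) and (b) of Lemma~\ref{lem-free-end}.
\end{proof}

\subsection{The holomorphic extension}

\begin{defn}
For an open interval $I\subseteq(-\pi,\pi)$ of length at most $\pi$, we shall
denote by $\Omega_I$ the set of all $x\in\C^{3n}$ such that $q_\gamma(x)\ne0$
and $\Arg q_\gamma(x)\in I$ for every $\gamma$. We shall denote by $\Omega$ the
union of these sets.
\end{defn}

Let $2\theta$ be the midpoint of $I$. If $e^{i\theta}x\in\Omega_I$, then
shrinking $\Im x$ to zero does not increase any $|\Arg q_\gamma(x)|$. So
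$\Omega_I$ retracts onto $e^{i\theta}\R^{3n}$ with the collision planes removed.
Those planes have codimension three, and therefore $\Omega_I$ is connected.

We shall use the coordinates $x_j^\pm=x_j^1\pm ix_j^2$ and $x_j^3$, in which
$x_j\cdot x_j=x_j^+x_j^-+(x_j^3)^2$. For $s\in\C$, let $R_s$ be the complex
rotation that multiplies each $x_j^\pm$ by $e^{\pm is}$. Let $x^\dagger$ be the
point obtained by conjugating all the coordinates $x_j^\pm$ and $x_j^3$. We
shall also write
\[
\zeta=e^{-it},\qquad\text{so that}\qquad
a^+(t)=-\alpha/\zeta\quad\text{and}\quad a^-(t)=-\alpha\zeta .
\]
Powers and logarithms will have their principal values.

\begin{proposition}
\label{prop-extension}
There is a holomorphic function $u$ on $\C\times\Omega$ such that
$u(t,e^{i\theta}x)=u_\theta(t,x)$ for $|\theta|<\pi/2$ and for real $x$ off the
collision planes. It solves the Schr\"odinger equation, with
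$V=\sum Z_\gamma q_\gamma^{-1/2}$, and it has the following properties.
\begin{enumerate}[\rm (a)]
\item $u(t+s,R_sx)=e^{-iEs}u(t,x)$ for all $s\in\C$.
\item $u(-\bar t,x^\dagger)=\overline{u(t,x)}$.
\item If $|\theta|\le3\pi/8$, $x\in\Omega$, and
$|\Arg q_\gamma(x)-2\theta|<\pi/2$ for all $\gamma$, then
\[
\log|u(t,x)|\le C\bigl(b(t)^2+b(t)|x|+|\Im(e^{-i\theta}x)|^2\bigr).
\]
\item For real $t$ we have $|u_\theta(t,x)|\le Ce^{C|x|}$, with one constant $C$
for all $0<\theta<\pi/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $I(\theta)=(2\theta-\pi/2,2\theta+\pi/2)\cap(-\pi,\pi)$. By
\eqref{eq-general} and \eqref{eq-sup}, the integral \eqref{eq-expansion} defines
a holomorphic function $u^\theta$ on $\C\times\Omega_{I(\theta)}$. It is
determined by its values on $e^{i\theta}\R^{3n}$, so it does not depend on $S$.
For real $x$, the function $s\mapsto u^\theta(t,e^sx)$ agrees on the line
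$\Im s=\theta$ with the $L^2$-valued continuation of $s\mapsto u_0(t,e^sx)$.
Hence
\[
u^\theta(t,e^{i\theta'}x)=u_{\theta'}(t,x)\qquad(2\theta'\in I(\theta)).
\]
The overlap of two of the sets $\Omega_{I(\theta)}$ is empty or is again a set
$\Omega_I$, and so it is connected. Therefore the functions $u^\theta$ fit
together.

The equation and the identities (a) and (b) hold on each $e^{i\theta}\R^{3n}$,
with $s$ real, and they extend by analytic continuation. Part (c) is
\eqref{eq-general} with $S=1$. Part (d) is \eqref{eq-general} for the path of
angle $\pi/4$, which runs along the real axis, with $S=1+|x|$.
\end{proof}

\subsection{Transport of decay to complex times}

When $|\zeta|$ and $|x|$ are both of size $\rho$, the bound in
Proposition~\ref{prop-extension}(c) is $e^{C\rho^2}$. We shall now show that,
under a sign condition, essentially nothing is lost in passing from real to
complex time. Let $\e\in\R^{3n}$ be the configuration with every electron at
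$(1,0,0)$.

\begin{theorem}
\label{thm-transport}
Given $\delta,C_0>0$, there are $C$ and $\rho_0$ with the following property.
Let $\rho\ge\rho_0$, $\pi/6\le\theta<\pi/2$ and $|\kappa|\le C_0$, and suppose
that
\[
|u_\theta(s,x')|\le C_0e^{\kappa|x'|}\qquad(s\in\R,\ x'\in\R^{3n}).
\]
Let $\rho^\delta\le|\zeta|\le\rho/\delta$, where $\zeta=e^{-it}$, and let $A$
belong to the path of angle $\pi/3$ and length $S=2\log|\zeta|$ from $t$.
Suppose that $x\in\Omega$ and that
\begin{enumerate}[\rm (i)]
\item $\pi/6<\Arg q_\gamma(x)<\pi$ for all $\gamma$, and
\item $\Re\bigl[e^{-2\pi i/3}\bigl(x_j\cdot x_j+2x_j\cdot A(r)\bigr)\bigr]
\ge\delta\rho^2\min(r,1)$ for all $j$ and all $r\in[0,S]$.
\end{enumerate}
Define $y$ by $x+a(t)=\rho e^{i\theta}\e+y$. Then
\[
\log|u(t,x)|\le\kappa\sqrt n\,\rho
+C\Bigl(\frac{|y|^2}{\log\rho}+\rho^{3/4}\Bigr).
\]
\end{theorem}

\begin{proof}
By (i), $u(t,x)$ is given by \eqref{eq-expansion} for the path of angle $\pi/3$.
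Here $\Im t_r=\Im t-r/2$, so $t_S$ is real, and
\begin{equation}
\label{eq-A}
A^-(r)=-\alpha\zeta\bigl(1-\exp(re^{2\pi i/3})\bigr),\qquad
A^+(r)=-\frac\alpha\zeta\bigl(1-\exp(-re^{2\pi i/3})\bigr).
\end{equation}
The length $S$ is comparable to $\log\rho$, so $\nu$ has total variation at most
$\rho^C$. It is therefore enough to estimate the integrand, uniformly in the
network.

We begin with $\cE$. We have $\cR(A,A)=\cR(A^+,A^-)$. The first bound in
\eqref{eq-R} gives $\cR(A^+,\overline{A^+})\le C$, and the second gives
$\cR(A^-,\overline{A^-})\le C|\zeta|^2G$. So Lemma~\ref{lem-action}, together
with (i), (ii) and the Cauchy--Schwarz inequality, yields
\begin{equation}
\label{eq-gain}
-\tfrac12\Re(e^{-2\pi i/3}\cE)\le-\tfrac12\delta\rho^2G+C\rho\sqrt G .
\end{equation}

Next we locate $m$. Since $x+A(S)=\rho e^{i\theta}\e+y-a(t_S)$, formula
\eqref{eq-mean} gives $e^{-i\theta}m=m_0+m_1$, where
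\[
m_0=\rho\,h_{\e}(S)\quad\text{and}\quad
e^{i\theta}m_1=h_{y-a(t_S)}(S)+\chi_B(S).
\]
The point $m_0$ is real, and $|m_0-\rho\e|\le\rho(1+S)G$ by \eqref{eq-deficit}.
The function $B(r)=a(t_r)-a(t_S)$ satisfies $|B|\le C|\zeta|e^{-r/2}$
everywhere, and
\[
|B(r)|\le CS|\zeta|^{1/4}(1-r/S)\qquad(r\ge3S/4).
\]
Split $B$ at $r=3S/4$, and apply the three parts of Lemma~\ref{lem-free-end}.
The result is
\begin{equation}
\label{eq-loss}
|m_1|_\Lambda^2\le C\Bigl(\frac{|y|^2+1}{S}+\frac{\rho^2G}{S}+S\sqrt\rho\Bigr).
\end{equation}

Finally we estimate $\cG$. By Cauchy's theorem in the radial variable, and
\eqref{eq-sup}, we may rotate its contour through the angle $\theta-\pi/3$. Up
to a phase, the integrand becomes
\[
\exp\bigl(-\tfrac12e^{2i(\theta-\pi/3)}\Lambda[x'-m_0-m_1]\bigr)\,
u_\theta(t_S,x').
\]
Since $\cos2(\theta-\pi/3)\ge1/2$, its modulus is at most
\[
C_0\exp\Bigl(-\tfrac18|x'-m_0|_\Lambda^2+3|m_1|_\Lambda^2
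+\kappa|m_0|+C_0\sqrt S\,|x'-m_0|_\Lambda\Bigr).
\]
Integrating, we obtain
\[
\log|\cG|\le\kappa\sqrt n\,\rho+C\bigl(\rho SG+S+|m_1|_\Lambda^2\bigr).
\]
Add this to \eqref{eq-gain} and use \eqref{eq-loss}. The terms that contain $G$
are
\[
-\tfrac12\delta\rho^2G+C\bigl(\rho\sqrt G+\rho SG+\rho^2G/S\bigr).
\]
For large $\rho$ their sum is at most $-\frac14\delta\rho^2G+C\rho\sqrt G$,
which is bounded above independently of $G$. The remaining terms are of the
required size.
\end{proof}

\section{Absence of Bound States}
\label{sec-absence}

In this section we shall prove the following result.

\begin{theorem}
\label{thm-main}
The operator $M$ has no eigenvalue other than, possibly, $1$. Moreover
$\Spec(M_\theta)\subseteq\Sigma$ for $0<\theta<\pi/2$.
\end{theorem}

We shall work in the Kramers--Henneberger frame, with the function
\[
\tilde u(t,X)=u(t,X-a(t)),\qquad\text{for which}\qquad
i\partial_t\tilde u=\bigl(T+V(X-a(t))\bigr)\tilde u .
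\]
There are three steps. We shall show that $\tilde u$ is very small near
$X=N\e$ when $\zeta$ is much larger than $N$. We shall then bring that smallness
down to $\zeta=\varepsilon N$ using the heat equation. A theorem of Carlson type
will finish the proof.

\subsection{A holomorphic disc}

For $k>0$ and $y\in\C^{3n}$ put
\[
|y|_k^2=\sum_j\bigl(k^2|y_j^+|^2+k^{-2}|y_j^-|^2+|y_j^3|^2\bigr).
\]

\begin{proposition}
\label{prop-disc}
Given $k_0>0$, there are $c$, $C$ and $N_0$ with the following property. Let
$N\ge N_0$ and $\tau\in\R$, and suppose that $k=(\alpha e^\tau/N)^{1/2}\ge k_0$.
If $|y|_k\le N^{3/5}$, and $q_\gamma(y)>0$ for every electronic pair, then
\[
\log|\tilde u(i\tau,N\e+y)|\le-ckN+C\,\frac{|y|_k^2}{\log N}.
\]
\end{proposition}

\begin{proof}
Put $t=i\tau$, $\zeta=e^\tau$, $w=\alpha\zeta N=k^2N^2$ and $\sigma_0=N^2+w$.
Then $1\le\sigma_0/w\le1+k_0^{-2}$. We shall use the truncated sector
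\[
\mathcal S=\bigl\{\,\sigma:|\Arg\sigma|\le3\pi/4,\ \ 0<|\sigma|\le w^{19/10}\,
\bigr\}.
\]
On $\mathcal S$, the quantity $|w+\sigma|$ is comparable to $w+|\sigma|$, so the
function $\varphi(\sigma)=\bigl((w+\sigma_0)/(w+\sigma)\bigr)^{1/4}$ is bounded.
Define $x(\sigma)$ by
\[
x_j^+=N(1+\varphi\eta_j^+),\qquad
x_j^-=\frac\sigma N(1+\varphi\eta_j^-),\qquad
x_j^3=\sqrt\sigma\,\varphi\eta_j^3 ,
\]
where $\eta\in\C^{3n}$ is determined by $x(\sigma_0)=N\e+y-a(t)$. Then
\[
|\eta|\le C(|y|_k+1)/\sqrt w\le Cw^{-1/5}.
\]
For nuclear pairs $q_\gamma(x(\sigma))=\sigma(1+O(|\eta|))$. For electronic
pairs $q_\gamma(x(\sigma))=\sigma\varphi^2q_\gamma(y)/\sigma_0$, and the
argument of this lies between $\frac12\Arg\sigma$ and $\Arg\sigma$. So
$x(\sigma)\in\Omega$, and Proposition~\ref{prop-extension}(c) applies with
$2\theta=\Arg\sigma$. It follows that $F(\sigma)=u(t,x(\sigma))$ is holomorphic
and bounded on $\mathcal S$.

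We shall estimate $F$ on the boundary. In doing so we shall use
Proposition~\ref{prop-extension}(a) to replace $(t,x)$ by a rotated pair
$(t',x')$. The rotation preserves the $q_\gamma$ and the products
$\zeta x_j^+$, and it will change $\log|F|$ only by $O(\log w)$.

\emph{The arc.} Rotate so that $\zeta'=w/(\alpha\sqrt\sigma)$. Then
$x'=\sqrt\sigma(\e+\varphi\eta)$, and Proposition~\ref{prop-extension}(c) gives
\begin{equation}
\label{eq-arc}
\log|F|\le C\bigl(w+|\sigma||\varphi\eta|^2\bigr)\le Cw^{21/20}.
\end{equation}

\emph{The rays.} Let $\Arg\sigma=3\pi/4$, and write
$\sigma-w=\rho^2e^{2i\theta}$, with $3\pi/8<\theta<\pi/2$. Then
$\max(w,|\sigma|)\le\rho^2\le w+|\sigma|$. Rotate so that
$\zeta'=w/(\alpha\rho e^{i\theta})$. We have
$cw^{1/20}\le|\zeta'|\le\rho/\alpha$, and
\[
x_j'^{\,+}=\rho e^{i\theta}(1+\varphi\eta_j^+),\qquad
x_j'^{\,-}=\frac{\sigma}{\rho e^{i\theta}}(1+\varphi\eta_j^-).
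\]
Since $a^-(t')=-w/(\rho e^{i\theta})$, it follows that
$x'+a(t')=\rho e^{i\theta}\e+y'$, with
\[
|y'|^2\le C\bigl(\rho^2|\varphi\eta|^2+1\bigr)\le C(|y|_k^2+1)\,\rho/\sqrt w .
\]
Condition (i) of Theorem~\ref{thm-transport} holds by the computation of the
$q_\gamma$ above. As for (ii), by \eqref{eq-A} the quantity
$x'_j\cdot x'_j+2x'_j\cdot A(r)$ equals
\[
\sigma\bigl(1+O(|\eta|)\bigr)
-w\bigl(1+O(|\eta|)\bigr)\bigl(1-\exp(re^{2\pi i/3})\bigr)
+O\bigl(\rho\min(r,1)\bigr).
\]
Now $\Re(e^{-2\pi i/3}\sigma)=|\sigma|\cos(\pi/12)$, and
\[
-\Re\Bigl[e^{-2\pi i/3}\bigl(1-\exp(re^{2\pi i/3})\bigr)\Bigr]
=\frac12-e^{-r/2}\cos\Bigl(\frac\pi3+\frac{\sqrt3\,r}2\Bigr)\ge c\min(r,1).
\]
The last inequality holds because the cosine is at most $1/2$ for
$r\le8\pi/(3\sqrt3)$, while $e^{-r/2}<1/10$ for larger $r$. This proves (ii),
and the theorem gives
\begin{equation}
\label{eq-ray}
\log|F(\sigma)|\le\kappa\sqrt n\,\rho
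+C\Bigl(\frac{(|y|_k^2+1)\rho}{\sqrt w\,\log N}+\rho^{3/4}\Bigr).
\end{equation}

To choose $\kappa$, put $s=|\sigma|/w$ and fix a small $s_0>0$. On $s\ge s_0$
the angle $\theta$ stays away from $\pi/2$. So by \eqref{eq-decay} we may take
$\kappa=-c_1$ for $s\ge1$, and $\kappa=0$ for $s_0\le s<1$. For $s<s_0$ we may
take $\kappa=C_1$, by Proposition~\ref{prop-extension}(d). The positive
constants $c_1$ and $C_1$ do not depend on $s_0$. By
Proposition~\ref{prop-extension}(b), with $y^\dagger$ in place of $y$, the same
bounds hold on the ray $\Arg\sigma=-3\pi/4$.

\emph{The maximum principle.} The value $\log|F(\sigma_0)|$ is at most the
average of $\log|F|$ against harmonic measure at $\sigma_0$. The map
$\sigma\mapsto(\sigma/w)^{2/3}$ takes $\mathcal S$ to a half-disc of radius
$w^{3/5}$. So the arc has harmonic measure $O(w^{-3/5})$, and by \eqref{eq-arc}
it contributes $O(w^{9/20})$. On the rays, harmonic measure is at most
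$Cs^{-1/3}(1+s)^{-4/3}ds$, and the part where $1\le s\le2$ has measure at least
$c$. Since $\rho$ is comparable to $\sqrt{w(1+s)}$, its integral over the rays
is $O(\sqrt w)$. The term $\kappa\sqrt n\rho$ in \eqref{eq-ray} contributes at
most $(-c+Cs_0^{2/3})\sqrt w$, with constants independent of $s_0$, and we fix
$s_0$ to make this negative. The other terms contribute
$C|y|_k^2/\log N+o(\sqrt w)$. Since $\sqrt w=kN$, the proof is complete.
\end{proof}

\begin{remark}
This is the step that distinguishes a bound state from a resonance. The upper
ray uses the outgoing property of $\psi$, and the lower ray uses the incoming
property.
\end{remark}

\subsection{Descent by the heat equation}

\begin{proposition}
\label{prop-descent}
Fix $\varepsilon>0$. If $N$ is sufficiently large, then
\[
\log\bigl|\tilde u\bigl(i\log(\varepsilon N),N\e+y\bigr)\bigr|
\le-N(\log N)^{3/2}
\]
for all real $y$ with $|y|\le\sqrt N\log N$ in which no two electrons coincide.
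\end{proposition}

\begin{proof}
For real $y$ in which no two electrons coincide, put
\[
f_\beta(\tau,y)=\tilde u(i\tau,N\e+R_{i\beta}y).
\]
We shall lower $\tau$ in unit steps, and adjust $\beta$ after each step so that
$|R_{i\beta}y|_k$ remains comparable to $|y|$. Let
\[
\ell=\log N,\qquad J=\lceil4\log\ell\rceil,\qquad d^2=Ne^{J/2},\qquad
\tau_j=\log(\varepsilon N)+j .
\]
Then $N\ell^2\le d^2\le2N\ell^2$. Consider the range
\[
\tau_{j-1}\le\tau\le\tau_j,\qquad|\beta-j/2|\le10,\qquad|y|\le(J+1)d
\qquad(1\le j\le J).
\]
In it, the number $k$ of Proposition~\ref{prop-disc} is comparable to $e^{j/2}$,
and $|R_{i\beta}y|_k\le CJd\le N^{3/5}$. So for large $N$ that proposition gives
\begin{equation}
\label{eq-apriori}
\log|f_\beta(\tau,y)|\le-ce^{j/2}N+d^2\ell^{-1/2}.
\end{equation}
Define
\[
s_j=\log\sup\bigl\{\,|f_{j/2}(\tau_j,y)|:|y|\le(j+1)d\,\bigr\}
\qquad(0\le j\le J).
\]
By \eqref{eq-apriori} we have $s_J\le-cd^2$, and we want to bound $s_0$.

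Complex rotations preserve the Laplacian and the electronic distances. Therefore
\[
-\partial_\tau f_\beta
=\bigl(\tfrac12\Delta_y-V_{\mathrm{el}}(y)-V_{\mathrm{nuc}}\bigr)f_\beta ,
\]
where $V_{\mathrm{el}}\ge0$ is the repulsion. The nuclear part
$V_{\mathrm{nuc}}$ is complex, but it is bounded in our range, since
$|q_\gamma|\ge N^2/2$ there for nuclear pairs. Apply It\^o's formula to
$f_{j/2}(\tau_{j-1}+r,y+W_r)$ with the Feynman--Kac weight, and stop when $r=1$
or when $|W_r|=d$. This is legitimate because Brownian motion almost surely
misses the collision planes, and $f_{j/2}$ and the weight are bounded. The
probability of stopping before $r=1$ is at most $Ce^{-cd^2}$. Using
\eqref{eq-apriori} on that event, we get
\[
\log\sup_{|y|\le jd}|f_{j/2}(\tau_{j-1},y)|\le C+\max(s_j,-cd^2).
\]

Next, $f_\beta(\tau,y)$ is holomorphic in $\beta$, and a change in $\Im\beta$ is
a real rotation of $y$. By the three lines theorem,
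$\log\sup_{|y|\le jd}|f_\beta(\tau_{j-1},y)|$ is a convex function of real
$\beta$. We interpolate between $\beta=j/2$ and $\beta=j/2-10$, where
\eqref{eq-apriori} applies, and evaluate at $\beta=(j-1)/2$. This gives
\[
s_{j-1}\le\tfrac{19}{20}\max(s_j,-cd^2)+d^2\ell^{-1/2}+C .
\]
Since $(19/20)^J\ge c\ell^{-1/4}$, iteration yields
\[
s_0\le-cd^2\ell^{-1/4}+20\bigl(d^2\ell^{-1/2}+C\bigr)\le-N\ell^{3/2}
\]
for large $N$, as required.
\end{proof}

\subsection{Vanishing of the bound state}

We need a form of Carlson's theorem. The power of the logarithm in it matters,
as the example $1/\Gamma(1+\lambda)$ shows.

\begin{lemma}
\label{lem-carlson}
Let $\Phi$ be holomorphic in a neighborhood of the half-plane
$\Re\lambda\ge0$, with $|\Phi(\lambda)|\le Ce^{C|\lambda|}$. If
$\log|\Phi(\lambda)|\le-\lambda(\log\lambda)^{3/2}$ for large positive
$\lambda$, then $\Phi=0$.
\end{lemma}

\begin{proof}
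For large $b$, the function
$\Psi(\lambda)=\Phi(\lambda)\exp\bigl(b(1+\lambda)\log(1+\lambda)\bigr)$ is
bounded on the imaginary axis. For every $s>0$, the function $e^{s\lambda}\Psi$
is also bounded on the positive axis, and it has order at most one. By the
Phragm\'en--Lindel\"of principle it is bounded in both quadrants. So it is
bounded by its supremum on the imaginary axis, which does not depend on $s$. Let
$s\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We use induction on $n$. The system with no electrons has monodromy operator
$1$, so we may assume the hypothesis of Proposition~\ref{prop-abc}. By part (a)
of that proposition, it suffices to show that the vector $\psi$ of
Subsection~\ref{subsec-complex-times} is zero.

Fix a small $\varepsilon>0$. Let $Y$ range over a small ball in $\R^{3n}$ around
the configuration whose $j$th electron is at $(j,0,0)$. For $\Re\lambda>0$ and
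$|\lambda|$ large, put
\[
\Phi(\lambda)=\tilde u\bigl(t,\lambda\e+\sqrt\lambda\,Y\bigr),
\qquad t=i\log(\varepsilon\lambda),
\]
so that $\zeta=\varepsilon\lambda$. Let us check that the point
$x=\lambda\e+\sqrt\lambda Y-a(t)$ lies in $\Omega$. For electronic pairs,
$q_\gamma(x)=\lambda q_\gamma(Y)$. For nuclear pairs,
\[
x_j\cdot x_j=(1+\alpha\varepsilon)\lambda^2
\bigl(1+c_j\lambda^{-1/2}+O(|\lambda|^{-1})\bigr),
\qquad c_j=Y_j^++\frac{Y_j^-}{1+\alpha\varepsilon}.
\]
The number $c_j$ is close to a positive real number. So when
$|\Arg\lambda|\ge\pi/4$, the term $c_j\lambda^{-1/2}$ moves the argument of
$x_j\cdot x_j$ from $2\Arg\lambda$ toward zero. Hence $x\in\Omega$, and $\Phi$
is holomorphic.

Suppose that $\pi/5\le\Arg\lambda<\pi/2$. We apply Theorem~\ref{thm-transport}
with $\rho e^{i\theta}=\lambda$ and $y=\sqrt\lambda Y$, taking $\kappa$ from
Proposition~\ref{prop-extension}(d). Condition (i) follows from the formulas
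above. By \eqref{eq-A},
\[
x_j\cdot x_j+2x_j\cdot A(r)=\lambda^2\bigl(1+O(\varepsilon)+o(1)\bigr),
\]
while $\Re(e^{-2\pi i/3}\lambda^2)\ge|\lambda|^2/2$. So (ii) holds if
$\varepsilon$ is small. We conclude that $|\Phi(\lambda)|\le e^{C|\lambda|}$. By
Proposition~\ref{prop-extension}(b), the same is true for
$-\pi/2<\Arg\lambda\le-\pi/5$.

In the remaining sector, Proposition~\ref{prop-extension}(c) with $\theta=0$
gives $|\Phi(\lambda)|\le e^{C|\lambda|^2}$. This sector has opening
$2\pi/5<\pi/2$, so the Phragm\'en--Lindel\"of principle improves the bound to
$e^{C|\lambda|}$. Proposition~\ref{prop-descent} and Lemma~\ref{lem-carlson},
applied to a translate of $\Phi$, now show that $\Phi=0$.

Fix a large positive $\lambda$, and let $Y$ vary. We find that $u(t,\cdot)$
vanishes on an open piece of a translate of $\R^{3n}$, inside the connected set
$\Omega_{(-\pi/2,\pi/2)}$. So it vanishes on that whole set. In particular
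$u_0(t)=\sum_le^{-i(E+l)t}\psi_{0,l}$ is zero. The summands are orthogonal, and
therefore $\psi=0$.
\end{proof}

\section{The Threshold and Complete Ionization}
\label{sec-threshold}

The argument above starts from exponential decay, which we have not established
for an eigenvector at the threshold. In this section we shall show by other
means that such eigenvectors can occur only at countably many frequencies.

\subsection{Finite kinetic energy}

The following lemma is a regularized virial theorem. The idea of obtaining
regularity of eigenvectors from an unbounded positive commutator is familiar
from singular Mourre theory; compare \cite{MS04}.

\begin{lemma}
\label{lem-kinetic}
Every eigenvector of $K$ belongs to $H^1$.
\end{lemma}

\begin{proof}
For $R\ge4$ put $F(\lambda)=R\arctan(\lambda/R)$ and
$g(\lambda)=(1+\lambda^2/R^2)^{-1/2}$. Both functions are bounded and
holomorphic on $|\Im\lambda|\le2$. So $F(D)$ preserves $H^2$, and
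$|p|^sF(D)=F(D-is)|p|^s$ on $H^2$ for $0\le s\le2$, and likewise for $g$. For
real $\lambda$ and $s\in\{1/2,1\}$, both $\Im F(\lambda+is)$ and
$|g(\lambda-is)|^2$ are comparable to $g(\lambda)^2$, uniformly in $R$.

By Kato's inequality $|x_\gamma|^{-1}\le C|p|$ and homogeneity, we can write
\[
V-\dot a(t)\cdot P=|p|^{1/2}B_t|p|^{1/2},
\]
where the $B_t$ are uniformly bounded and commute with $D$. Let $f\in H^2$ and
$f_t=U(t,0)f$. Then
\begin{align*}
\frac d{dt}\langle f_t,F(D)f_t\rangle
&=\bigl\langle|p|f_t,\Im F(D+i)|p|f_t\bigr\rangle
+2\bigl\langle|p|^{1/2}f_t,B_t\Im F(D+\tfrac i2)|p|^{1/2}f_t\bigr\rangle\\
&\ge c\,\bigl\||p|g(D)f_t\bigr\|^2-C\bigl\||p|^{1/2}g(D)f_t\bigr\|^2\\
&\ge c\,\bigl\||p|g(D)f_t\bigr\|^2-C\|f\|^2,
\end{align*}
with constants independent of $R$. Since $F(D)$ is bounded, and rotations
commute with $D$ and $|p|$, we obtain
\[
\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau
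\bigl\||p|g(D)e^{-itK}f\bigr\|^2dt\le C\|f\|^2 .
\]
An eigenprojection $\Pi$ of $K$ is the strong limit of time averages of
$e^{it(E-K)}$. By convexity and lower semicontinuity,
$\||p|g(D)\Pi f\|\le C\|f\|$. This extends to all $f\in L^2$, and the lemma
follows on letting $R\to\infty$.
\end{proof}

\subsection{The exceptional frequencies}

We now return to the units of the introduction, in which $K=H(0)-\omega L$ and
$M=e^{-2\pi iK/\omega}$.

\begin{theorem}
\label{thm-countable}
Fix $n$, $Z$ and $\alpha$. The set of $\omega>0$ for which $1$ is an eigenvalue
of $M$ is at most countable.
\end{theorem}

\begin{proof}
At such a frequency there are $l\in\Z$ and $\psi\ne0$ with
$K\psi=\omega l\psi$. By Lemma~\ref{lem-kinetic}, the function
$\chi_\omega(x)=\psi(x/\omega)$ lies in $H^1$. By homogeneity it satisfies
\[
(\omega T+V-\alpha P^1-L-l)\chi_\omega=0
\]
when tested against any vector in $H^1$ with finitely many angular momentum
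components. Here $P^1$ is the first component of $P$.

Suppose that $\omega\ne\omega'$ occur with the same $l$. Let $\Pi_k$ be the
projection onto $|L|\le k$. Test the equation for $\chi_\omega$ against
$\Pi_k\chi_{\omega'}$, test the equation for $\chi_{\omega'}$ against
$\Pi_k\chi_\omega$, and subtract the conjugate of the second identity from the
first. The terms containing $L$ cancel. As $k\to\infty$ we obtain
\[
(\omega-\omega')\,\langle\nabla\chi_{\omega'},\nabla\chi_\omega\rangle=0 .
\]
So for each $l$ the gradients $\nabla\chi_\omega$ are nonzero and pairwise
orthogonal in a separable Hilbert space, and there are at most countably many of
them.
\end{proof}

\subsection{Ionization}

Together with Theorem~\ref{thm-countable}, the next result gives the second
theorem in the introduction.

\begin{theorem}
For all $n$, $Z$, $\alpha>0$ and $\omega>0$, the spectrum of $M$ on
$\ker(M-1)^\perp$ is purely absolutely continuous. For every $f$ in that
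subspace and every $R>0$,
\[
\lim_{t\to\pm\infty}\int_{|x|\le R}|U(t,0)f|^2\,dx=0 .
\]
\end{theorem}

\begin{proof}
The first assertion follows from Theorem~\ref{thm-main} and
Proposition~\ref{prop-abc}(c). It implies that $K$ is absolutely continuous on
the same subspace, so that $e^{-itK}f\to0$ weakly.

The space $H^2\cap\dom(K)=H^2\cap\dom(L)$ is dense and invariant under
$e^{-itK}$, so it is a core for $K$. Let $\chi$ be a smooth, compactly supported
cutoff function. On the support of $\chi$ the operator $L$ is of first order
with bounded coefficients. So for $g$ in the core, pairing $Kg$ with $\chi^2g$
gives
\[
\|\chi g\|_{H^1}\le C\bigl(\|Kg\|+\|g\|\bigr).
\]
Thus $\chi(K+i)^{-1}$ is compact, and hence $\chi e^{-itK}f\to0$ in norm. The
ball $|x|\le R$ is invariant under rotations, and
$U(t,0)=e^{-i\omega tL}e^{-itK}$, so the theorem follows.
\end{proof}

\end{document}
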